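# Cichoń's maximum with singular values, in all four orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We force Cichoń's maximum, without large cardinals, with $\operatorname{cov}(\mathcal N)=\aleph_\omega$ and with $\operatorname{non}(\mathcal M)$, $\operatorname{cov}(\mathcal M)$, $\mathfrak d$, $\operatorname{non}(\mathcal N)$, $\operatorname{cof}(\mathcal N)$ and $\mathfrak c$ singular as well. Over a model of GCH, the same construction realizes every assignment of uncountable regular cardinals that obeys Cichoń's diagram and $\operatorname{non}(\mathcal M)\le\operatorname{cov}(\mathcal M)$. It also shows that $\operatorname{cf}(\operatorname{cov}(\mathcal M))<\operatorname{add}(\mathcal M)$ is consistent.

## 1. Introduction

Let $\mathcal N$ and $\mathcal M$ be the null and meager ideals, and let $\mathcal E$ be the $\sigma$-ideal generated by the closed null sets.

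### Previous results

Shelah [Sh] showed that $\operatorname{cov}(\mathcal N)$ can have countable cofinality. Cardona, Mejía and Uribe-Zapata [CMU] strengthened this by forcing
$$\operatorname{add}(\mathcal N)<\mathfrak b=\operatorname{non}(\mathcal E)<\operatorname{cov}(\mathcal N)=\lambda<\operatorname{non}(\mathcal M)=\lambda^+<\operatorname{cov}(\mathcal M)=\mathfrak c,$$
where $\lambda$ may have countable cofinality. They ask the following in [CMU, §12].

1. Can the left side of the diagram be separated with $\operatorname{cov}(\mathcal N)$ singular and $\operatorname{cov}(\mathcal N)^+<\operatorname{non}(\mathcal M)$? Can this be done in Cichoń's maximum?
2. Is $\operatorname{non}(\mathcal M)<\operatorname{cov}(\mathcal M)$ consistent with $\operatorname{non}(\mathcal M)$ singular?

They also report a model, due to Goldstern, Kellner, Mejía and Shelah, of Cichoń's maximum with a singular right side. It uses large cardinals, and they list removing these as open.

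For regular values, there are four strict orders of the independent entries with $\operatorname{non}(\mathcal M)<\operatorname{cov}(\mathcal M)$. Two are known to be consistent:

- $\operatorname{cov}(\mathcal N)<\mathfrak b$ with $\mathfrak d<\operatorname{non}(\mathcal N)$ [GKS];
- $\mathfrak b<\operatorname{cov}(\mathcal N)$ with $\operatorname{non}(\mathcal N)<\mathfrak d$ [KST].

Neither needs large cardinals [GKMS]. The other two are listed as open in [CM].

Finally, $\operatorname{cf}(\operatorname{cov}(\mathcal M))\ge\operatorname{add}(\mathcal N)$ holds in ZFC [BI]. Bartoszyński and Judah [BJ2] asked whether $\operatorname{add}(\mathcal N)$ can be replaced by $\operatorname{add}(\mathcal M)$ here.

I know of no earlier solution to any of these problems. The following theorem settles all of them.

### New results

**Theorem 1.** Suppose that uncountable cardinals satisfy
$$\theta_0\le\theta_i\le\theta_3\le\rho\le\lambda_3\le\lambda_i\le\lambda_0\le\chi\qquad(i=1,2).$$
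Put $\theta_2^*=\theta_2$ if $\operatorname{cf}\theta_2\ge\theta_0$, and $\theta_2^*=\theta_2^+$ otherwise. Assume:

1. $\theta_0,\theta_1,\rho$ are regular, and $\operatorname{cf}\theta_3\ge\theta_1$;
2. $\operatorname{cf}\theta_2\ge\theta_0$ or $\theta_1<\theta_2$;
3. $\lambda_i^{<\theta_0}=\lambda_i$ for all $i\le 3$, $\ \lambda_1^{<\theta_1}=\lambda_1$, $\ \lambda_3^{<\theta_3}\le\lambda_1$, $\ \lambda_2^{<\theta_2^*}\le\lambda_0$, and $\chi^{\aleph_0}=\chi$.

Then a ccc poset forces $\mathfrak c=\chi$ and
$$\begin{array}{llll}
\operatorname{add}(\mathcal N)=\theta_0,&\mathfrak b=\theta_1,&\operatorname{cov}(\mathcal N)=\theta_2,&\operatorname{non}(\mathcal M)=\theta_3,\\
\operatorname{cof}(\mathcal N)=\lambda_0,&\mathfrak d=\lambda_1,&\operatorname{non}(\mathcal N)=\lambda_2,&\operatorname{cov}(\mathcal M)=\lambda_3.
\end{array}$$
It also forces $\operatorname{add}(\mathcal M)=\operatorname{non}(\mathcal E)=\theta_1$ and $\operatorname{cof}(\mathcal M)=\operatorname{cov}(\mathcal E)=\lambda_1$.

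Under GCH, $\lambda^{<\theta}\le\lambda^+$ for $\theta\le\lambda$, and $\lambda^{<\theta}=\lambda$ for $\theta\le\operatorname{cf}\lambda$. Taking $\rho=\theta_3$ and $\rho=\theta_3^+$, respectively, gives two corollaries.

**Corollary 2 (GCH).** Every assignment of uncountable regular cardinals that obeys Cichoń's diagram and $\operatorname{non}(\mathcal M)\le\operatorname{cov}(\mathcal M)$ is forced by a ccc poset. In particular, all four orders are consistent.

**Corollary 3 (GCH).** Assign distinct uncountable cardinals to the nine independent entries, obeying the diagram and $\operatorname{non}(\mathcal M)<\operatorname{cov}(\mathcal M)$. A ccc poset forces this assignment provided that the values satisfy:

- (a) $\operatorname{add}(\mathcal N)$ and $\mathfrak b$ are regular, and $\operatorname{cf}\mathfrak c>\omega$;
- (b) $\operatorname{non}(\mathcal M)$ and $\mathfrak d$ have cofinality at least $\mathfrak b$;
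- (c) $\operatorname{cov}(\mathcal M)$, $\operatorname{non}(\mathcal N)$ and $\operatorname{cof}(\mathcal N)$ have cofinality at least $\operatorname{add}(\mathcal N)$;
- (d) if $\operatorname{cov}(\mathcal N)<\mathfrak b$, then $\operatorname{cf}(\operatorname{cov}(\mathcal N))\ge\operatorname{add}(\mathcal N)$.

Conditions (a)–(c) are necessary in ZFC [BJ, BI]. Under the hypothesis of (d), ZFC proves $\operatorname{cf}(\operatorname{cov}(\mathcal N))>\omega$ [B, BJ]. I do not know whether all of (d) is necessary. Thus Corollary 3 is a complete characterization when $\mathfrak b<\operatorname{cov}(\mathcal N)$. The case $\operatorname{cov}(\mathcal M)<\operatorname{non}(\mathcal M)$ is not treated here.

For example, the following is consistent relative to ZFC:
$$\operatorname{add}(\mathcal N)=\aleph_2,\quad \mathfrak b=\aleph_3,\quad \operatorname{cov}(\mathcal N)=\aleph_\omega,\quad \operatorname{non}(\mathcal M)=\aleph_{\omega_3},\quad \operatorname{cov}(\mathcal M)=\aleph_{\omega_3+\omega_2},$$
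$$\mathfrak d=\aleph_{\omega_3\cdot2},\quad\operatorname{non}(\mathcal N)=\aleph_{\omega_3\cdot3},\quad\operatorname{cof}(\mathcal N)=\aleph_{\omega_3\cdot4},\quad\mathfrak c=\aleph_{\omega_3\cdot5}.$$
Here seven values are singular, and $\operatorname{cf}(\operatorname{cov}(\mathcal M))=\aleph_2<\operatorname{add}(\mathcal M)$.

### Method and credits

We use a finite support iteration in which each iterand sees only some of the earlier generic reals. The structure that records this is countably saturated. Hence the Borel statements forced about countably many coordinates depend only on the isomorphism type of those coordinates. We can therefore prove each preservation statement in a different iteration, built for that statement alone. Finitely additive measures appear only in these auxiliary iterations.

Several ideas are borrowed.

- Non-transitive memory, limits along finitely additive measures, and the counting idea behind Proposition 10 come from [Sh], as developed in [KST, CMU].
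- Our guides are a version of the guardrails of [GMS, GKS].
- The forcing of type E and the partition argument in Proposition 9(d) adapt ideas of Osuga and Kamo [OK].
- Proposition 9(a) adapts an argument of Kamburelis [K].
- The closure step in Proposition 7 is modelled on the proof of Kuratowski's free set theorem.

Besides standard forcing and the extension theorem for finitely additive measures on Boolean algebras, we use these facts.

- A *slalom* is a $\varphi\in\prod_n[\omega]^{\le n+1}$. It *captures* $f\in\omega^\omega$ if $f(n)\in\varphi(n)$ for almost all $n$. Then $\operatorname{add}(\mathcal N)$ is the least size of a family that no single slalom captures, and $\operatorname{cof}(\mathcal N)$ is the least number of slaloms needed to capture all of $\omega^\omega$ [BJ, §2.3].
- $\operatorname{add}(\mathcal M)=\min\{\mathfrak b,\operatorname{cov}(\mathcal M)\}$ and $\operatorname{cof}(\mathcal M)=\max\{\mathfrak d,\operatorname{non}(\mathcal M)\}$ [BJ].
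- $\min\{\mathfrak b,\operatorname{non}(\mathcal N)\}\le\operatorname{non}(\mathcal E)$ and $\operatorname{cov}(\mathcal E)\le\max\{\mathfrak d,\operatorname{cov}(\mathcal N)\}$ [BS].

## 2. Frames

Fix $\rho$. A *vertex* $a$ has a rank $\operatorname{rk}a<\rho$ and one of five types. It has one *slot* $a^i$ for each *sort* $i$ listed below. Slots inherit the rank of their vertex.

| type | forcing | sorts |
|---|---|---|
| C | Cohen | 0 |
| A | localization | 0, 1, 2, 3 |
| D | Hechler | 1, 3 |
| B | random | 2, 3 |
| E | eventually different | 3 |

A pair of slots $(u,v)$ is *admissible* if $\operatorname{rk}u<\operatorname{rk}v$ and one of the following holds:

- $u$ has sort 0;
- $u$ and $v$ have the same sort, and $v$ belongs to a vertex of type A or D.

Admissibility is transitive. A *frame* is a set $L$ of vertices with a transitive relation $\prec$ on its slots that consists of admissible pairs. Only 0-slots can lie below a 0-slot. Subframes carry the induced relation. Embeddings preserve types and ranks, and preserve $\prec$ in both directions. We write $L_{<\gamma}$ and $L_{\le\gamma}$ for restrictions by rank.

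The *memory* $M_a$ of a C-vertex is empty. For other types, $M_a$ is the set of $b$ of lower rank such that $u\prec v$ for every admissible pair consisting of a slot $u$ of $b$ and a slot $v$ of $a$. Embeddings preserve the relation $b\in M_a$ in both directions. Moreover:

**(M1)** If $c\in M_b$, $b\in M_a$ and $b$ has type A, then $c\in M_a$.

**(M2)** If $a$ has type B or E, then $M_a$ contains every vertex of lower rank that has no 0-slot. A vertex $b$ with a 0-slot lies in $M_a$ iff $b^0$ is below every slot of $a$.

For (M1), given an admissible pair $(c^i,v)$, interpolate $b^i$. Property (M2) is immediate.

Suppose that frames $L_i$ pairwise intersect in a common subframe $Y$. Their *amalgam over $Y$* is their union, with the transitive closure of the union of the relations. In a chain, each excursion outside $L_i$ starts and ends in $Y$ and can be contracted. So each $L_i$ is a subframe of the amalgam. Also, if $u\preceq v$ with $u$ in $L_i$, $v$ in $L_j$ and $i\ne j$, then $u\preceq w\preceq v$ for some slot $w$ of $Y$.

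A frame $L$ is *saturated* if, for every countable $S\subseteq L$, every one-vertex extension of $S$ embeds into $L$ over $S$.

An extension $L\supseteq S$ is *tame* if for every 0-slot $v$ of $L$ there is a countable set $D_v$ of 0-slots of $S$ such that every slot $u\preceq v$ of $S$ is $\preceq$ some member of $D_v$.

**Lemma 4.** Tameness is transitive. An amalgam of copies of $S$ over $Y\subseteq S$ is tame over each copy. Every frame has a tame saturated extension.

*Proof.* Transitivity is immediate. For the second claim, let $D_v$ consist of the slot corresponding to $v$ in the given copy.

The amalgam of $L$ with a one-vertex extension of a countable $S\subseteq L$ is tame over $L$: for a new $v$, let $D_v$ be the set of 0-slots of $S$. Perform all such amalgamations successively, taking unions at limits, and repeat for $\omega_1$ rounds. ∎

## 3. The forcing of a frame

### The iterands

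Define $e_0=1$, $h(n)=2^{2^{e_n}}$ and $e_{n+1}=e_nh(n)$. Let $\Omega=\prod_nh(n)$, with the uniform product measure $\mu$. It has $e_n$ nodes of length $n$. We write $[s]$ for a cylinder, and $\mu(q\mid r)=\mu(q\cap r)/\mu(r)$.

For each type, the conditions are the following nonempty closed sets, ordered by inclusion.

- **C:** cylinders in $\omega^\omega$.
- **A:** sets $\{x\in[s]:\forall n\ \varphi(n)\subseteq x(n)\}$ of slaloms, where $\sup_n|\varphi(n)|<\infty$.
- **D:** sets $\{x\in[s]:\forall n\ge|s|\ x(n)\ge f(n)\}\subseteq\omega^\omega$.
- **B:** closed subsets of $\Omega$ of positive measure.
- **E:** products $\prod_nA_n\subseteq\Omega$ such that, for some $d$, $|h(n)\setminus A_n|\le(n+2)^d$ for all $n$. Such a condition has *degree at most $d$*, and it has positive measure.

Conditions are coded by reals in the usual way. Call a set *negligible* if it is empty (types C, A, D) or null (types B, E). Cylinders are conditions, and the intersection of two conditions is a condition or is negligible.

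Let $Q$ be any family of conditions of one type that contains the cylinders and is closed under non-negligible intersections. Then $Q$ is $\sigma$-linked. For B and E use Lebesgue density, and for the other types use long stems.

If $q_1\cap\dots\cap q_n\setminus(q'_1\cup\dots\cup q'_m)$ is non-negligible, where all these sets are in $Q$, then it contains a member of $Q$: intersect $q_1\cap\dots\cap q_n$ with a suitable cylinder. This has two consequences.

- The generic real $g$ satisfies $q\in G\iff g\in q$ for $q\in Q$.
- For types B and E and $r\in Q$, the map $q\mapsto\mu(q\mid r)$ extends to a finitely additive probability on the Boolean completion $\operatorname{RO}(Q)$.

### The iteration

Each vertex $a$ of a frame $L$ will have a generic real $g_a$. A *term over $Y\subseteq L$* is a ground model Borel function of countably many of the variables $g_b$, $b\in Y$. The set of these $b$ is its *support*. We identify a term with the name for its value.

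Let $Q_a$ be the set of values of those terms over $M_a$ whose values are always conditions of the type of $a$. It is a family as above. Take the finite support iteration of length $\rho$ whose $\gamma$-th iterand is the finite support product of the $Q_a$ with $\operatorname{rk}a=\gamma$. This iteration is ccc.

We use its dense subset $P(L)$ of finite functions $p$ on $L$ such that each $p(a)$ is a condition-valued term over $M_a$. Here $p\le p'$ iff $\operatorname{dom}p\supseteq\operatorname{dom}p'$ and $p{\restriction}L_{<\operatorname{rk}a}\Vdash p(a)\subseteq p'(a)$ for all $a\in\operatorname{dom}p'$. We have
$$p\in G\iff \forall a\in\operatorname{dom}p\ \ g_a\in p(a).$$
This is a Borel statement about countably many generic reals.

If $L_{<\gamma}\subseteq Y\subseteq L_{\le\gamma}$, then $P(Y)$ is a complete subforcing of $P(L)$. Write $V[Y]$ for its extension. By ccc, every $P(Y)$-name for a real is forced to equal a term over $Y$. The same holds for $Y=L$.

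An embedding $\pi$ translates terms, conditions and Borel statements by renaming variables.

**Lemma 5 (transfer).** Let $L,L'$ be saturated, let $S\subseteq L$ be countable, and let $\pi:S\to L'$ be an embedding.

1. $P(L)$ forces a Borel statement about $\langle g_a:a\in S\rangle$ iff $P(L')$ forces its translate.
2. Let $p$ and $\tau$ involve only vertices of $S$, and let $H\subseteq S$ consist of vertices of rank $\gamma$. If $p\Vdash\tau\notin V[L_{<\gamma}\cup H]$, then $\pi p\Vdash\pi\tau\notin V[L'_{<\gamma}\cup\pi H]$.
3. If $L_{<\gamma}$ is a subframe of $L'$, then the generic reals of $P(L')$ indexed by $L_{<\gamma}$ are generic for $P(L_{<\gamma})$.

*Proof.* (1) Force with the countable partial isomorphisms from $L$ to $L'$ that extend $\pi$. This forcing is $\sigma$-closed. By saturation it adds an isomorphism $L\to L'$, so (1) holds in the extension $V'$.

There are no new terms in $V'$. By induction on $\gamma\le\rho$, the order of $P(L_{<\gamma})$ and its forcing relation for Borel statements are the same in $V$ and $V'$. Indeed, the order is defined from the Borel statements forced at earlier stages. Once the posets agree, every $V'$-generic filter is $V$-generic, so the forcing relations agree by Borel absoluteness. The same holds for $L'$. Hence (1) holds in $V$.

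(2) Otherwise some extension of $\pi p$ forces $\pi\tau$ to equal a term over $L'_{<\gamma}\cup\pi H$. By saturation, extend $\pi^{-1}$ to the countably many vertices involved. Then (1) gives a contradiction.

(3) Compatibility of conditions and predensity of countable sets can be expressed by whether certain Borel statements are forced. Apply (1) to inclusion maps and use ccc. ∎

## 4. Means

Fix a set $W$ partitioned into nonempty finite *blocks* $I_k$, $k<\omega$. A *mean* is a positive linear functional $m$ on $\ell^\infty(W)$ such that $m(1)=1$, and $m(f)=0$ whenever $f$ has average zero on all but finitely many blocks.

An ultrafilter limit of block averages is a mean. We write $m(Z)$ for $m(1_Z)$, and $m_\ell(f_\ell)$ for $m(\langle f_\ell:\ell\in W\rangle)$.

**Lemma 6.** Let $m$ be a mean and $\mathbb Q$ a forcing. For each $r\in\mathbb Q$, let $\nu_r$ be a finitely additive probability on $\operatorname{RO}(\mathbb Q)$ with $\nu_r(r)=1$. Let $\mathrm E_r$ be its integral on bounded names for real numbers. In the extension, let $U$ be an ultrafilter on $G$ that contains $\{r'\in G:r'\le r\}$ for all $r\in G$. Then
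$$m'(f)=\lim_{r\to U}m_\ell(\mathrm E_r\dot f_\ell),$$
where $\dot f$ is any uniformly bounded name for $f$, defines a mean extending $m$.

*Proof.* Each $\mathrm E_r$ is positive and linear, fixes constants, and respects every equation or inequality forced by $r$. Suppose that two names have the same value, or that $f\ge0$, or that the block averages of $f$ vanish from $k$ on. Each such fact is forced by $U$-almost every $r$. This gives independence of the name and all the required properties. ∎

In particular, means extend to every generic extension.

A *guide* on a frame $S$ assigns a finite sequence $s_a$ to each vertex of type B, D or E. To each vertex of type A or C it assigns a condition-valued term $r_a$ over $M_a\cap S$. For $\varepsilon>0$, a condition-valued term $q$ over $M_a\cap S$ is *$\varepsilon$-guided at $a$* if:

- for types A and C, $q=r_a$;
- for type D, all values of $q$ have stem $s_a$;
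- for types B and E, all values of $q$ satisfy $\mu(q\mid[s_a])\ge1-\varepsilon$.

For types A, C and D, the values of the guided terms at $a$ form a centered set.

**Proposition 7.** Let $S$ be a frame with a guide. Let $\Gamma$ be a finite set of ranks with maximum $\beta$, and let $F$ be a finite set of B- and E-vertices of $S$ with ranks in $\Gamma$. There are a saturated $L\supseteq S$ and a name $m$ for a mean in $V[L_{\le\beta}]$, extending a mean of $V[L_{<\beta}]$, such that the following hold for all ground model sequences of terms.

**(O)** Suppose that the vertices $a_\ell\in S$ have a common rank in $\Gamma$, the map $\ell\mapsto a_\ell$ is finite-to-one, and $q_\ell$ is $\varepsilon$-guided at $a_\ell$. Then
$$\Vdash\ m\{\ell:g_{a_\ell}\in q_\ell\}\ge1-\varepsilon.$$

**(R)** Suppose that $a\in F$ and the $q_\ell$ are $\varepsilon$-guided at $a$, with uniformly bounded degree if $a$ has type E. Then there is a condition-valued term $r$ over the memory of $a$ in $L$ such that
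$$\Vdash\ g_a\in r\ \Rightarrow\ m\{\ell:g_a\in q_\ell\}\ge1-2\varepsilon.$$

**(T)** In the situation of (R), if $a$ has type E, then
$$\Vdash\ \lim_n m\{\ell:[g_a{\restriction}n]\cap q_\ell\ne\emptyset\text{ and }g_a\notin q_\ell\}=0.$$

*Proof.* Fix $\Gamma$. We use an additional closure property.

**(Cl)** If $a\in F$ and the $\tau_\ell$ are $[0,1]$-valued terms over $M_a\cap S$, then $m_\ell(\tau_\ell)$ is forced to equal a term over the memory of $a$ in $L$.

Let $\gamma\in\Gamma\cup\{\beta+1\}$ and suppose that $F\subseteq S_{\le\gamma}$. A *solution at $\gamma$* is a tame saturated $L\supseteq S$ together with a name $m$ for a mean in $V[L_{<\gamma}]$ such that:

- (Cl) holds for all $a\in F$;
- (O), (R) and (T) hold for vertices of rank below $\gamma$.

We show that solutions exist for all $S$, all guides and all $F$. The induction is on $\gamma$, and within it on the number of members of $F$ of rank $\gamma$. If $\gamma=\min\Gamma$ and $F=\emptyset$, use Lemma 4 and any mean. Two steps remain.

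**Closure step.** Suppose that $a\in F$ has rank $\gamma$. Put
$$Y=(M_a\cap S)\cup(F\setminus\{a\}),\qquad \kappa=(|S|+2)^{\aleph_0}.$$
Let $S_1$ be the amalgam of $\kappa^+$ copies of $S$ over $Y$. By (M1), $M_b\cap S\subseteq Y$ for every A-vertex $b\in Y$. So the copies of the guide agree on $Y$ and form a guide on $S_1$. By induction there is a solution $(L_1,m)$ at $\gamma$ for $S_1$ and $F\setminus\{a\}$.

There are at most $\kappa$ sequences of $[0,1]$-valued terms over $M_a\cap S$. Their $m$-values are therefore terms over a single set $Z\subseteq(L_1)_{<\gamma}$ of size at most $\kappa$. For each $b\in Z$ with a 0-slot, take a set $D_{b^0}$ witnessing tameness over $S_1$. Choose a copy of $S$ that has no slot outside $Y$ in any of these sets. Identify $S$, including $a$, with this copy. We claim:

> If $u$ is a slot of $S$ and $u\preceq b^0$ for some $b\in Z$, then $u$ is below every slot of $a$.

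Indeed, $u$ is $\preceq$ a member of $D_{b^0}$, and that member lies in another copy (possibly in $Y$). Hence $u\preceq w$ for a 0-slot $w$ of $Y$. Members of $F$ have no 0-slots, so the vertex of $w$ lies in $M_a$. The claim follows from (M2).

Obtain $L_2$ from $L_1$ by adding all pairs $(u,v)$ such that $u\preceq b^0$ for some $b\in Z$ and $v$ is $\succeq$ some slot of $a$. The set of these $u$ is downward closed and consists of 0-slots of rank below $\gamma$. The set of these $v$ is upward closed and consists of slots of nonzero sort and rank at least $\gamma$. Thus $L_2$ is a frame.

By the claim, $S$ is still a subframe. The relation is unchanged below rank $\gamma$ and among 0-slots, so $L_2$ is tame over $S$. Memories have only grown, and $Z\subseteq M_a$ in $L_2$ by (M2).

Let $L$ be a tame saturated extension of $L_2$. By Lemma 5(3), $V[L_{<\gamma}]$ is a generic extension of $V[(L_1)_{<\gamma}]$. Extend $m$ to it. All properties already obtained persist, and (Cl) now holds for $a$ as well.

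**Forcing step.** Given a solution $(L,m)$ at $\gamma\in\Gamma$, we find one at the next member $\gamma'$ of $\Gamma\cup\{\beta+1\}$, with the same $L$ and $F$.

Work in $V[L_{<\gamma}]$, and let $\mathbb Q$ be the product of the $Q_a$ of rank $\gamma$. Choose finitely additive probabilities on $\operatorname{RO}(Q_a)$ as follows.

- For $r\in Q_a$, let $\nu_{a,r}$ concentrate on $r$. For types B and E, require $\nu_{a,r}(q)=\mu(q\mid r)$.
- For $a\in S$ of type B or E, let $\nu_a=\nu_{a,[s_a]}$. For other $a\in S$, let $\nu_a$ give measure one to the values of all guided terms. For $a\notin S$, choose $\nu_a$ arbitrarily.

The algebras $\operatorname{RO}(Q_a)$ are independent in $\operatorname{RO}(\mathbb Q)$. For $r\in\mathbb Q$, let $\nu_r$ extend the product of the $\nu_{a,r(a)}$ for $a\in\operatorname{dom}r$ and the $\nu_a$ for $a\notin\operatorname{dom}r$. Let $m'$ be given by Lemma 6.

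In (O), each $r$ satisfies $a_\ell\notin\operatorname{dom}r$ for almost all $\ell$. For these $\ell$, the event $g_{a_\ell}\in q_\ell$ has $\nu_r$-measure at least $1-\varepsilon$. This proves (O).

For (R) and (T) we use the following consequence of the definition of $m'$:

$(*)$ Let $r_0\in Q_a$, and suppose that $m_\ell(\mu(q_\ell\mid r))\ge c$ for all $r\subseteq r_0$ in $Q_a$. Then $g_a\in r_0$ implies $m'\{\ell:g_a\in q_\ell\}\ge c$.

*Type B.* For Borel $X\subseteq\Omega$, put $\nu(X)=m_\ell(\mu(q_\ell\cap X))$. Since $0\le\nu\le\mu$, this is a measure. Also $\nu([s_a])\ge(1-\varepsilon)\mu([s_a])$. Let
$$r_0=\{x\in[s_a]:\forall n\ge|s_a|\ \ \nu([x{\restriction}n])\ge(1-2\varepsilon)\mu([x{\restriction}n])\}.$$
The set $[s_a]\setminus r_0$ is a disjoint union of cylinders on each of which $\mu-\nu$ exceeds $2\varepsilon\mu$. So $r_0$ is closed and $\mu(r_0\mid[s_a])\ge1/2$. By (Cl), $r_0$ is given by a term over $M_a$.

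For closed $r\subseteq r_0$, approximation from above by clopen sets gives $\nu(r)\ge(1-2\varepsilon)\mu(r)$. Now $(*)$ yields (R).

*Type E.* Write $q_\ell=\prod_iA_i^\ell$, with degree at most $d$. For $i\ge1$, put
$$Z_i=\{y<h(i):m\{\ell:y\notin A_i^\ell\}>i^{-2}\}.$$
Then $|Z_i|\le i^2(i+2)^d$. This is less than $h(i)$ for all $i\ge n_0$, where $n_0\ge 1$ depends only on $d$. For a node $\sigma$ of length $n\ge n_0$, put
$$r_\sigma=\{x\in[\sigma]:\forall i\ge n\ x(i)\notin Z_i\},\qquad W_\sigma=\{\ell:[\sigma]\cap q_\ell\ne\emptyset\}.$$
By (Cl), $r_\sigma\in Q_a$. For any condition $r\subseteq r_\sigma$,
$$\mu(q_\ell\mid r)\ge1_{W_\sigma}(\ell)-\sum_{i\ge n}\mu(x(i)\notin A_i^\ell\mid r).$$
The $i$-th summand is at most $(i+2)^d/(h(i)\mu(r))$, so the series converges uniformly in $\ell$. The mean of that summand is
$$\sum_{y\notin Z_i}\mu(x(i)=y\mid r)\,m\{\ell:y\notin A_i^\ell\}\le i^{-2}.$$
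Hence $(*)$ gives
$$g_a\in r_\sigma\ \Rightarrow\ m'\{\ell:g_a\in q_\ell\}\ge m(W_\sigma)-\sum_{i\ge n}i^{-2}.$$

Every condition meets some $r_\sigma$. So $g_a\in r_{g_a\restriction n}$ for all large $n$, and (T) follows.

For (R), fix $n\ge\max(n_0,|s_a|)$ with $\sum_{i\ge n}i^{-2}<\varepsilon$. The average of $m(W_\sigma)$ over the $\sigma\supseteq s_a$ of length $n$ is at least $1-\varepsilon$. Take $r_\sigma$ for the first such $\sigma$ with $m(W_\sigma)\ge1-\varepsilon$. By (Cl), this is given by a term over $M_a$.

Extending $m'$ to $V[L_{<\gamma'}]$ completes the induction. The solution at $\beta+1$ comes from a forcing step, so its mean extends a mean of $V[L_{<\beta}]$. ∎

## 5. Preservation

Throughout this section, $L$ is saturated and $\xi$ denotes a C-vertex of rank 0. A ground model set $R\subseteq L$ is *A-closed* if it includes the memory of each of its A-vertices. It is *AD-closed* if this also holds for its D-vertices.

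### Copying a condition

Call $p$ *prepared* if there are a guide and numbers $\varepsilon_a>0$ with $\sum_{a\in\operatorname{dom}p}\varepsilon_a<1/16$ such that each $p(a)$ is $\varepsilon_a$-guided, and has bounded degree when $a$ has type E.

Every $p$ has a prepared extension whose new coordinates have rank below the largest rank $\gamma$ occurring in $p$. We prove this by induction on $\gamma$, with any positive bound in place of $1/16$. Allot half of the bound to the coordinates of rank $\gamma$. Strengthen $p{\restriction}L_{<\gamma}$ to decide suitable $s_a$ and degrees for them, using Lebesgue density for types B and E. Redefine each such term of type B, D or E to be $[s_a]$ on the Borel set where the decided property fails. Then apply the induction hypothesis to the lower part.

Now let $R$ be A-closed, let $\xi\notin R$, and let $p$ be prepared with $p(\xi)=[s]$. Let $T$ be a countable subframe containing $\operatorname{dom}p$ and the supports of all terms under consideration. Put
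$$K=\{\xi\}\cup\{b\in T:b\text{ has type A and }\xi\in M_b\}.$$
Then $K\cap R=\emptyset$. By (M1), $\xi\notin M_a$ implies $K\cap M_a=\emptyset$.

Amalgamate copies of $T$, indexed by $t\in\omega^{<\omega}$, over $T\setminus K$. Then amalgamate copies of the result, indexed by $k<\omega$, over $T\cap R$. This gives a frame $S$ and embeddings $\pi_{k,t}:T\to S$. Vertices of $T\cap R$ are fixed. Vertices of $K$ have one copy for each pair $(k,t)$. All other vertices have one copy for each $k$.

Let $p_{k,t}$ be $\pi_{k,t}p$, with the condition at $\pi_{k,t}\xi$ strengthened to $[s^\frown t]$. Write $q^a_{k,t}=p_{k,t}(\pi_{k,t}a)$. We have:

**(P1)** If $a\ne\xi$ and $\xi\notin M_a$, then $q^a_{k,t}$ does not depend on $t$.

**(P2)** If $a\in R$ and $M_a\subseteq R$, then $q^a_{k,t}=p(a)$.

Consequently, each A- or C-vertex of $S$ carries at most one of these terms. So there is one guide on $S$ for which every $q^a_{k,t}$ is $\varepsilon_a$-guided.

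Let $\tau$ be a term over $T\cap R$. By Lemma 5, in any saturated extension of $S$, the condition $p_{k,t}$ forces about $(\tau,g_{\pi_{k,t}\xi})$ every Borel statement that $p$ forces about $(\tau,g_\xi)$.

**Lemma 8.** Suppose that $R$ is AD-closed. Apply Proposition 7 to $S$, where $\Gamma$ is the set of ranks in $\operatorname{dom}p$ and $F$ is the set of B- and E-vertices in $R\cap\operatorname{dom}p$. Call the result $(L^*,m)$. Given $t:W\to\omega^{<\omega}$, put $p_\ell=p_{k,t(\ell)}$ for $\ell\in I_k$. Then some $r\in P(L^*)$ forces
$$m\{\ell:p_\ell\in G\}>7/8.$$
Moreover, $r$ can be chosen to depend only on $\langle p_\ell{\restriction}R:\ell\in W\rangle$.

*Proof.* Let $\operatorname{dom}r=R\cap\operatorname{dom}p$. For $a\in F$, take $r(a)$ from (R). For the other $a\in\operatorname{dom}r$, take $r(a)=p(a)$ and use (P2). For $a\in\operatorname{dom}p\setminus R$, use (O). The total loss is at most $2\sum_a\varepsilon_a<1/8$. ∎

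### The basic preservation properties

For each $j$, let $\langle C_{j,i}:i<\omega\rangle$ list the clopen subsets of $2^\omega$ of measure at most $2^{-j}$. For $c\in\omega^\omega$, let $N(c)$ be the null set $\limsup_jC_{j,c(j)}$.

**Proposition 9.** Let $R$ be A-closed, let $\xi\notin R$, and let $\tau$ be a term over $R$. Then $P(L)$ forces the following.

- **(a)** If $\tau$ is a slalom, it does not capture $g_\xi$.
- **(b)** Suppose that $R$ is AD-closed. If $\tau\in\omega^\omega$, then $g_\xi\not\le^*\tau$. If $\tau$ is a closed null subset of $2^\omega$, then $(g_\xi\bmod2)\notin\tau$.
- **(c)** Suppose that $R$ is AD-closed and $\xi\notin M_a$ for all $a\in R$. If $\tau$ is a closed nowhere dense subset of $\omega^\omega$, then $g_\xi\notin\tau$.
- **(d)** Suppose that $\xi\notin M_a$ for all B-vertices $a\in R$. If $\tau\in2^\omega$, then $\tau\in N(g_\xi)$.

*Proof.* In each case, suppose that a prepared $p$ forces the contrary. Write $p(\xi)=[s]$ and $j=|s|$. If the contrary statement has the form "for almost all $n$", we may assume that $p$ forces it for all $n\ge j$. Form the copies $p_{k,t}$.

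**(a)** Work in any saturated extension of $S$. Consider $p_{k,\langle k\rangle}$ for $k<k^*$, where $k^*>2(j+1)$. The $k$-th of these conditions forces $k\in\tau(j)$.

At each vertex, intersect a largest subfamily of the conditions assigned to it whose intersection is non-negligible. This is a Borel operation, so it defines a condition $r$.

Nothing is lost except at B- and E-vertices $a\in R$. At such a vertex, averaging over $[s_a]$ shows that at most $\varepsilon_ak^*$ indices are lost. Thus $r$ forces $|\tau(j)|\ge k^*/2>j+1$, a contradiction.

**(b)** Use Lemma 8 with $I_k=\{k\}$ and $t(k)=\langle k\rangle$. Then $r$ forces $\tau(j)\ge k$ for infinitely many $k$, which is impossible.

For the second assertion, let $I_k$ be the set of binary strings of length $k$, and let $t(\ell)=\ell$. Then $r$ forces that, for infinitely many $k$, the set $\tau$ meets $[(s\bmod2)^\frown\ell]$ for at least half of the $\ell\in I_k$. So $\tau$ has positive measure, a contradiction.

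**(c)** Use Lemma 8 with singleton blocks and constant functions $t$. By (P1), the same $r$ works for every constant. So $r$ forces that $\tau$ meets $[s^\frown t]$ for every $t\in\omega^{<\omega}$, a contradiction.

**(d)** Work in any saturated extension of $S$. Let $z=|\operatorname{dom}p|$ and $\varepsilon=\min_a\varepsilon_a$, and let $d$ bound the degrees in $p$.

For an integer $n$, let $l$ be least with $2^l\ge2^je_n^z$. Let $\mathcal T$ be the family of all $e_n^z$-element sets of binary strings of length $l$. Each member of $\mathcal T$ determines a clopen set $C_{j,i}$, and we identify it with the sequence $t=\langle i\rangle$. Thus
$$p_{k,t}\Vdash\tau{\restriction}l\notin t\qquad(t\in\mathcal T).$$
Put $k^*=\lceil2|\mathcal T|/\varepsilon^2\rceil$. We have $\log_2|\mathcal T|\le2^{j+1}e_n^z$, whereas $\log_2h(i)=2^{e_i}$. So we can fix $n$ large enough that
$$k^*|\mathcal T|(i+2)^d<h(i)\quad\text{for all }i\ge n.\tag{1}$$

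Call a subfamily of $\mathcal T$ *$y$-rich* if every set of at most $y$ strings of length $l$ is contained in one of its members. Then $\mathcal T$ is $e_n^z$-rich. If a $yy'$-rich family is split into $y'$ pieces, some piece is $y$-rich. Otherwise, the union of one counterexample for each piece would be a counterexample for the whole family.

We build a generic filter rank by rank, treating the $a\in\operatorname{dom}p$ in order of rank. When we treat $a$, the generic below its rank has been chosen, so the $q^a_{k,t}$ are actual conditions. We choose conditions at the copies of $a$ and put them into the generic at that rank.

We also shrink a current family $\mathcal T'\subseteq\mathcal T$, starting from $\mathcal T$ and losing a factor of at most $e_n$ in richness at each step. The requirement at $a$ is:

> For each $t\in\mathcal T'$, the chosen conditions imply $q^a_{k,t}$ for all but at most $2\varepsilon_ak^*$ of the $k<k^*$.

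*Types A, C, D.* At each copy of $a$, the finitely many conditions in question are centered. Choose their intersection.

*Type B, $a\in R$.* By (P1), $q^a_{k,t}$ does not depend on $t$. As in (a), at least $(1-\varepsilon_a)k^*$ of these $k^*$ sets have an intersection of positive measure. Choose it.

*Type E, $a\in R$.* For each $t\in\mathcal T'$, averaging gives a point that lies in $q^a_{k,t}$ for at least $(1-\varepsilon_a)k^*$ values of $k$. Let $\sigma_t$ be its restriction to $n$. Shrink $\mathcal T'$ so that $\sigma_t$ is a constant $\sigma$, losing a factor of $e_n$ in richness. Intersect $[\sigma]$ with all the $q^a_{k,t}$, for $k<k^*$ and $t\in\mathcal T'$, that meet it. By (1), the result is a condition. Choose it.

*Type B or E, $a\notin R$.* There is one copy of $a$ for each $k$. Choose independent random points $x_k\in[s_a]$. For a fixed $t$, Chebyshev's inequality gives
$$\Pr\big(|\{k<k^*:x_k\notin q^a_{k,t}\}|>2\varepsilon_ak^*\big)\le\frac1{\varepsilon_a^2k^*}\le\frac1{2|\mathcal T|}.$$
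So with positive probability this event occurs for no $t$. Almost surely, each set $\bigcap\{q^a_{k,t}:t\in\mathcal T',\ x_k\in q^a_{k,t}\}$ has positive measure. Fix points with both properties, and choose these intersections.

At the end, $\mathcal T'$ is 1-rich. Since $2\sum_a\varepsilon_a<1$, for each $t\in\mathcal T'$ some $p_{k,t}$ lies in the generic filter. So $\tau{\restriction}l$ belongs to no member of $\mathcal T'$. This contradicts 1-richness. ∎

### Small cofinality of cov(N)

The next result shows that only finitely many random memories matter for any one real.

**Proposition 10.** In the $P(L)$-extension, for every $x\in2^\omega$ there are a countable ground model set $S_0\subseteq L$ and a finite set $H_0$ of B-vertices with the following property. If $R\supseteq S_0$ is AD-closed and $\xi\notin R\cup\bigcup_{a\in H_0}M_a$, then $x\in N(g_\xi)$.

*Proof.* Let $\gamma$ be least with $x\in V[L_{<\gamma}]$. If $\gamma\le1$, let $S_0$ support a term over $L_{<1}$ for $x$. The forcing at rank 0 is a product, so $g_\xi$ is Cohen over $V[x]$ for $\xi\notin S_0$. This suffices.

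For $\gamma>1$, we distinguish two cases.

- **Case I.** $\gamma=\beta+1$, and $x\in V[Y]$ for some $Y=L_{<\beta}\cup H$ with $H$ a finite set of vertices of rank $\beta$. Let $H_0$ be the set of B-vertices in $H$.
- **Case II.** Otherwise. If $\gamma$ is a limit, let $Y=L_{<\gamma}$ and $H=\emptyset$. If $\gamma=\beta+1$, choose a countable set $H$ of vertices of rank $\beta$ such that $x\in V[Y]$ for $Y=L_{<\beta}\cup H$. Let $H_0=\emptyset$.

In Case II, each condition of $P(Y)$ lies in $P(Y')$ for some $Y'=L_{<\gamma'}\cup H'$, where $\gamma'<\gamma$ and $H'\subseteq H$ is a finite set of vertices of rank $\gamma'$. We have $x\notin V[Y']$ for every such $Y'$.

Let $\tau$ be a term over $Y$ with value $x$, and let $S_0$ consist of its support together with $H$. Choose $p_0\in G\cap P(Y)$ that forces $\tau\notin V[L_{<\beta}]$ in Case I, and forces $\tau\notin V[Y']$ for all the sets $Y'$ above in Case II.

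Let $R$ and $\xi$ be as in the statement. We show that $p_0\Vdash\tau\in N(g_\xi)$. If not, there is a prepared $p\le p_0$ in $P(Y)$, with $p(\xi)=[s]$ and $j=|s|$, that forces $\tau\notin C_{j,g_\xi(j)}$. In Case I we may assume $H\subseteq\operatorname{dom}p$.

*A counting fact.* Put $\delta=2^{-j}$. Let $I_k$ be the family of $2^k$-element sets of binary strings of length $k+j$. "Density" will refer to the uniform probability on $I_k$. Call a string $\sigma$ of length $k+j$ *rare* for $Z\subseteq I_k$ if $\{\ell\in Z:\sigma\in\ell\}$ has density at most $\delta/4$. Then:
$$\text{a set $Z$ of density at least $1/2$ has at most $16/\delta$ rare strings.}\tag{2}$$
To see this, take $y$ distinct rare strings, and let $X(\ell)$ be the fraction of them that lie in $\ell$. The events $\sigma\in\ell$ have probability $\delta$ and nonpositive covariances. So $X$ has expectation $\delta$ and variance at most $\delta/y$. Hence
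$$\delta/4\ge\mathbb E(1_ZX)\ge\delta/2-\sqrt{\delta/y},$$
which proves (2).

Each $\ell\in I_k$ determines a clopen set $C_{j,i}$. Put $t(\ell)=\langle i\rangle$ and apply Lemma 8. Take a $P(L^*)$-generic $G^*$ containing $r$. Let $x^*$ be the value of $\tau$, and let $Z=\{\ell:p_\ell\in G^*\}$. Then $m(Z)>7/8$, and
$$x^*{\restriction}(k+j)\notin\ell\quad\text{for all }\ell\in Z\cap I_k.\tag{3}$$
Since $Z\ne\emptyset$, Lemma 5(2) shows that the non-membership statements forced by $p$ hold for $x^*$, with $L^*$ in place of $L$. We contradict them using the fact that a tree whose levels have bounded size gains no branches in an extension.

*Case II.* Choose $Y'=L_{<\gamma'}\cup H'$ as above with $p\in P(Y')$, and put $Y^*=L^*_{<\gamma'}\cup H'$. Since $H'\subseteq R$, all $p_\ell$ lie in $P(Y^*)$.

In $V[Y^*]$, consider the tree of strings that some condition of the quotient forcing forces to be initial segments of $\tau$. It has no terminal nodes. A node of length $k+j$ belongs to no $\ell\in Z\cap I_k$, so it is rare for $Z\cap I_k$. For infinitely many $k$, this set has density at least $1/2$. By (2), the levels of the tree have bounded size. So $x^*\in V[Y^*]$, a contradiction.

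*Case I.* Let $U$ be the set of $\ell$ such that $g_a\in p_\ell(a)$ for every $a\in H$ not of type E. For each such $a$ we have $\xi\notin M_a$, because $R$ is AD-closed and by the choice of $H_0$. So $U$ is a union of blocks, by (P1).

For an integer $n$, let $Z'$ be the set of $\ell$ such that $p_\ell{\restriction}L^*_{<\beta}\in G^*$ and $[g_a{\restriction}n]$ meets $p_\ell(a)$ for every E-vertex $a\in H$. Only finitely much information about the generic reals of rank $\beta$ is used, so $Z'\in V[L^*_{<\beta}]$. Also $Z\subseteq Z'\cap U$. By (T), fix $n$ so large that
$$m((Z'\cap U)\setminus Z)<\delta/16.$$

For $J\subseteq\omega$, write $\bar m(J)=m(\bigcup_{k\in J}I_k)$. Let $J$ be the set of $k$ such that, in $I_k$, the set $Z$ has density at least $1/2$ and $(Z'\cap U)\setminus Z$ has density at most $\delta/4$. By Markov's inequality, each of these two requirements fails on a set of $\bar m$-measure at most $1/4$. So $\bar m(J)\ge1/2$.

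If $k\in J$, then $I_k\subseteq U$. By (3), $x^*{\restriction}(k+j)$ is then rare for $Z'\cap I_k$.

Let $\Sigma_k$ be the set of rare strings for $Z'\cap I_k$ if that set has density at least $1/2$, and let $\Sigma_k=\emptyset$ otherwise. Consider the tree
$$\big\{\sigma\in2^{<\omega}:\bar m\{k:\sigma\text{ has an extension in }\Sigma_k\}\ge1/2\big\}.$$
It belongs to $V[L^*_{<\beta}]$, because $Z'$ does and $m$ extends a mean of that model. By (2), its levels have size at most $32/\delta$. The real $x^*$ is a branch, so $x^*\in V[L^*_{<\beta}]$. This is a contradiction. ∎

## 6. Proof of Theorem 1

### The frame

We build a saturated frame in which every slot $u$ of sort $i$ has a *label* $\Lambda(u)\in[\lambda_i]^{<\theta_i}$. As the one exception, the 2-slot of an A-vertex may have any label in $[\lambda_2]^{<\theta_2^*}$. All of $\theta_0,\theta_1,\theta_2^*,\theta_3$ have cofinality at least $\theta_0$. They are also all at most $\rho$, since $\theta_2^*\ne\theta_2$ only when $\theta_2$ is singular.

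Write $u\leadsto v$ if $(u,v)$ is admissible and $\Lambda(u)\cap\lambda_i\subseteq\Lambda(v)$, where $i$ is the sort of $v$. This relation is transitive.

Let $L_0$ have one vertex for every choice of type, rank and permitted labels. Add $\chi$ further C-vertices of rank 0 with empty label. Take $\leadsto$ as the relation of $L_0$. By assumption 3, $L_0$ has size $\chi$, with at most $\lambda_0$ A-vertices and at most $\lambda_1$ D-vertices. Identify each $\xi<\lambda_0$ with the C-vertex of rank 0 and label $\{\xi\}$.

We extend $L_0$, giving each vertex $b$ a *height* with $\operatorname{rk}b\le\operatorname{ht}b<\rho$. On $L_0$, the height is the rank. We maintain two properties.

**(I1)** $u\prec v$ implies $u\leadsto v$.

**(I2)** If $u$ is a slot of $b$, $v$ is a slot of $L_0$ of rank above $\operatorname{ht}b$, and $u\leadsto v$, then $u\prec v$.

Suppose that $S$ is a countable subframe of the current frame and $S\cup\{a\}$ is a one-vertex extension. Put
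$$\Lambda(a^i)=\lambda_i\cap\bigcup\{\Lambda(w):w\text{ is a slot of }S\text{ and }w\prec a^i\}.$$
These countable unions are permitted labels. For the 2-slot of a B-vertex, this uses that only 0-slots contribute. If $a^i\prec v$ with $v$ in $S$, then each contributing $w$ satisfies $w\prec v$, so $a^i\leadsto v$. Thus (I1) holds on $S\cup\{a\}$.

Choose $\operatorname{ht}a<\rho$ at least as large as $\operatorname{rk}a$ and all heights in $S$. Take the union of the two frames, add the pairs $(a^i,v)$ demanded by (I2), and close transitively. Then (I1) and (I2) hold.

Both frames remain subframes. A chain that uses an added pair $(a^i,v)$ ends above rank $\operatorname{ht}a$, hence outside $S\cup\{a\}$. If such a chain starts at an old slot, it enters $a^i$ from a slot $w$ of $S$. Then $w\leadsto v$, so $w\prec v$ already held by (I2).

Perform all such extensions successively, for $\omega_1$ rounds. Since $\chi^{\aleph_0}=\chi\ge\rho$, the result is a saturated frame $L$ of size $\chi$. We force with $P(L)$. There are $\chi$ terms and $\chi$ distinct Cohen reals, so $\mathfrak c=\chi$.

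### Lower bounds on the left, upper bounds on the right

Let $S\subseteq L$ have size below $\rho$. By (I2), a vertex $a\in L_0$ not of type C satisfies $S\subseteq M_a$ provided that:

- its rank exceeds all heights in $S$;
- each $\Lambda(a^i)$ includes $\Lambda(u)\cap\lambda_i$ for all slots $u$ of $S$ with $(u,a^i)$ admissible.

Such a vertex of type A exists if $|S|<\theta_0$. One of type D exists if $|S|<\theta_1$, because $\operatorname{cf}\theta_3\ge\theta_1$.

For types B and E, only labels of 0-slots need to be covered. Their union has size below $\theta_0$ if $|S|<\theta_0$, and size at most $|S|$ otherwise. So a suitable B-vertex exists if $|S|<\theta_2$, and a suitable E-vertex exists if $|S|<\theta_3$.

For countable $S$, the B- and E-vertices of $L_0$ with labels of size below $\theta_0$ suffice. There are at most $\lambda_2$ and $\lambda_3$ of these, respectively.

By density, $g_a$ has the following effect on objects given by terms over $M_a$.

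- For type A, it captures every function in $\omega^\omega$.
- For type D, it dominates every function in $\omega^\omega$.
- For type B, it avoids every $G_\delta$ null subset of $\Omega$.
- For type E, it is eventually different from every point of $\Omega$. So these points lie in one meager set determined by $g_a$.

Every real is given by a term with countable support. By ccc, a set of fewer than $\theta_i$ reals is given by terms over a ground model set of size below $\theta_i$. We conclude that
$$\operatorname{add}(\mathcal N)\ge\theta_0,\quad\mathfrak b\ge\theta_1,\quad\operatorname{cov}(\mathcal N)\ge\theta_2,\quad\operatorname{non}(\mathcal M)\ge\theta_3,$$
$$\operatorname{cof}(\mathcal N)\le\lambda_0,\quad\mathfrak d\le\lambda_1,\quad\operatorname{non}(\mathcal N)\le\lambda_2,\quad\operatorname{cov}(\mathcal M)\le\lambda_3.$$

### The reverse inequalities

Let $S\subseteq L$ be countable and $i\le3$. Put
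$$U_i=\lambda_i\cap\bigcup\{\Lambda(u):u\text{ is a slot of }S\text{ of sort }0\text{ or }i\}.$$
Then $|U_i|<\theta_i$ for $i\ne2$, and $|U_2|<\theta_2^*$. Let $R_i$ be the set of vertices all of whose slots $u$ of sort 0 or $i$ satisfy $\Lambda(u)\cap\lambda_i\subseteq U_i$. By (I1):

- $R_i$ includes $S$ and is A-closed. For $i=1,3$ it is AD-closed.
- If $\xi\in\lambda_i\setminus U_i$, then $\xi\notin R_i$, and $\xi\notin M_a$ for every $a\in R_i$ that has a slot of sort $i$.

Every B-vertex has a slot of sort 2, and every vertex with nonempty memory has a slot of sort 3. So parts (a), (b), (d) and (c) of Proposition 9 apply to $R_0,R_1,R_2$ and $R_3$, respectively. Taking $S$ to support the object in question, we obtain the following in the extension.

0. Each slalom captures $g_\xi$ for fewer than $\theta_0$ of the $\xi<\lambda_0$.
1. Each function dominates $g_\xi$ for fewer than $\theta_1$ of the $\xi<\lambda_1$. Each set in $\mathcal E$ contains $g_\xi\bmod2$ for fewer than $\theta_1$ of the $\xi<\lambda_1$.
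2. Each real avoids $N(g_\xi)$ for fewer than $\theta_2^*$ of the $\xi<\lambda_2$.
3. Each meager set contains $g_\xi$ for fewer than $\theta_3$ of the $\xi<\lambda_3$.

It follows that
$$\operatorname{add}(\mathcal N)\le\theta_0,\quad\mathfrak b,\operatorname{non}(\mathcal E)\le\theta_1,\quad\operatorname{cov}(\mathcal N)\le\theta_2^*,\quad\operatorname{non}(\mathcal M)\le\theta_3.$$
Since $\rho\le\lambda_i$ is regular, $\lambda_i$ is not a union of fewer than $\lambda_i$ sets of size below $\rho$. Therefore also
$$\operatorname{cof}(\mathcal N)\ge\lambda_0,\quad\mathfrak d,\operatorname{cov}(\mathcal E)\ge\lambda_1,\quad\operatorname{non}(\mathcal N)\ge\lambda_2,\quad\operatorname{cov}(\mathcal M)\ge\lambda_3.$$

It remains to show $\operatorname{cov}(\mathcal N)\le\theta_2$ when $\theta_2^*\ne\theta_2$. In that case $\theta_1<\theta_2$, by assumption 2. Given $x\in2^\omega$, take $S_0$ and $H_0$ from Proposition 10, and form $U_1$ and $R_1$ from $S_0$. Then $x\in N(g_\xi)$ for every $\xi<\theta_2$ outside
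$$U_1\cup\bigcup_{a\in H_0}\Lambda(a^2).$$
This is a finite union of sets of size below $\theta_2$, so such a $\xi$ exists. Hence the null sets $N(g_\xi)$, $\xi<\theta_2$, cover $2^\omega$.

The values of $\operatorname{add}(\mathcal M)$, $\operatorname{cof}(\mathcal M)$, $\operatorname{non}(\mathcal E)$ and $\operatorname{cov}(\mathcal E)$ now follow from the facts quoted in §1. ∎
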